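\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{question}[theorem]{Question}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\G}{\Gamma}
\newcommand{\Trop}{\operatorname{Trop}}
\newcommand{\Star}{\operatorname{Star}}
\newcommand{\td}{\operatorname{td}}
\newcommand{\codim}{\operatorname{codim}}

\begin{document}

\title[Fusion over the Multiplicative Group]
{Fusion of Algebraically Closed Fields over the Multiplicative Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
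In every characteristic we construct an $\omega$-stable structure
$(K,\cdot,+,\oplus)$ in which both additions make $K$ an algebraically
closed field, the additions agree on a proper algebraically closed
subfield~$k$, and
\[
  \td_+(x_1,\dots,x_n/k)+\td_\oplus(x_1,\dots,x_n/k)\ge n
\]
whenever $x_1,\dots,x_n$ are multiplicatively independent modulo~$k^*$.
We axiomatize its complete theory. We do the same for any finite number
of fields, and for fields of different characteristics whose
multiplicative groups are identified modulo constants. The finiteness
theorem for atypical intersections on which such constructions usually
rest is false in positive characteristic. We replace it by a theorem on
Minkowski sums of tropical varieties that come from different fields.
\end{abstract}

\maketitle

\section*{Introduction}

A \emph{fusion} of two structures is a stable common expansion in which
they interact as little as possible. The notion is due to
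Hrushovski~\cite{Hr}, who showed for instance that two algebraically
closed fields, of any characteristics, can be placed on one set so that
the result is strongly minimal.

One may also require the two structures to share a given reduct. Hasson
and Hils~\cite{HH} studied this problem, and Baudisch, Martin-Pizarro and
Ziegler~\cite{BMZ} solved it when the reduct is a vector space over a
finite field. Thus two fields of the same positive characteristic can be
made to share their addition. The multiplicative group is harder, because
it is not $\aleph_0$-categorical, and Wagner's survey~\cite{Wa} notes that
fusion over it has not been carried out in general.

The closest known constructions combine a field with a second structure
that is linear. They are Poizat's green fields~\cite{Po}, which were
collapsed to finite rank in~\cite{BHMW}, and Zilber's fields with raising
to powers~\cite{Zi2}, all of characteristic zero. Green fields have
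recently been constructed in positive characteristic as well~\cite{Gr}.

Here the second structure is another field. Let $k_1\subset K_1$ and
$k_2\subset K_2$ be pairs of algebraically closed fields, and suppose that
$K_1^*/k_1^*$ has been identified with $K_2^*/k_2^*$. The inequality that
expresses minimal interaction is
\begin{equation}\label{eq:schanuel}
  \td_{K_1}(x_1,\dots,x_n/k_1)+\td_{K_2}(x_1,\dots,x_n/k_2)\ge n
\end{equation}
for independent elements $x_1,\dots,x_n$ of the common group.

\begin{question}\label{q:main}
Is \eqref{eq:schanuel} a first-order condition? If so, do the generic
structures satisfying it have an $\omega$-stable theory?
\end{question}

\begin{remark}
The subfields $k_j$ take care of torsion. If the characteristics differ,
then $K_1^*$ and $K_2^*$ are not isomorphic, so some quotient must be
taken. If they agree, one can ask for an isomorphism $K_1^*\cong K_2^*$
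that extends a field isomorphism $k_1\cong k_2$.
\end{remark}

We answer both parts of the question affirmatively, in both settings.

\begin{theorem}\label{thm:intro}
\textup{(a)} In every characteristic there is an $\omega$-stable structure
$(K,k,\cdot,+,\oplus)$ such that $(K,+,\cdot)$ and $(K,\oplus,\cdot)$ are
algebraically closed fields, $k$ is a common proper algebraically closed
subfield, and \eqref{eq:schanuel} holds.

\textup{(b)} For any two characteristics there is an $\omega$-stable
structure consisting of proper pairs $k_j\subset K_j$ of algebraically
closed fields of these characteristics and an isomorphism
$K_1^*/k_1^*\cong K_2^*/k_2^*$ for which \eqref{eq:schanuel} holds.
\end{theorem}

Theorem~\ref{thm:fusion} gives the full statement, with any finite number
of fields and explicit axioms for the complete theory. These are free, or
uncollapsed, fusions. Their Morley rank is infinite, and we make no claim
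about fusions of finite rank.

The first half of Question~\ref{q:main} is a problem on unlikely
intersections. One needs a finite list of multiplicative relations that
accounts for all solutions of an overdetermined system. In characteristic
zero such lists come from the ``weak CIT'' \cite{BoMZ,Po,Zi1}, a
consequence of Ax's theorem~\cite{Ax}. This fails in characteristic~$p$.
If $C$ is the line $x+y=1$ in a two-dimensional torus, then $C\times C$
contains the graphs of all powers of Frobenius. Each graph is an atypical
intersection with a two-dimensional subtorus, and together they are dense.
The principal new case is therefore that in which both characteristics are
positive. Our substitute for the weak CIT is derived from the following
result, in which $\Trop$ denotes tropicalization for the trivial valuation.

\begin{theorem}\label{thm:sum}
For $1\le j\le m$, let $X_j$ be an irreducible subvariety of the
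$n$-dimensional torus over an algebraically closed field~$k_j$. Then
\[
  \dim\bigl(\Trop X_1+\dots+\Trop X_m\bigr)=n
\]
if and only if $\sum_j\dim\pi(X_j)\ge e$ for every surjective monomial
map $\pi$ onto a torus of dimension~$e$.
\end{theorem}

When the fields $k_j$ coincide, the sum is the tropicalization of the
pointwise product $X_1\cdots X_m$. The theorem is then a toric counterpart
of results of Debarre~\cite{De} on sums in abelian varieties; compare also
the formula of Draisma, Rau and Yuen~\cite{DRY} for the dimension of an
amoeba. When the characteristics differ there is no product variety to
work with. We show that a suitable product of fans still satisfies the
Hodge index theorem, and that this suffices. The Hodge index theorem for
fans that we use belongs to the theory of Ross~\cite{Ro} and
Br\"and\'en--Leake~\cite{BL}.

\section{Preliminaries}\label{sec:prelim}

This section fixes notation, proves two easy lemmas, and quotes two
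theorems. Varieties are defined over algebraically closed fields.

\begin{list}{}{\setlength{\labelwidth}{4.5em}\setlength{\leftmargin}{5.5em}
\setlength{\labelsep}{1em}}
\item[$\TT^n$] the split torus of dimension $n$, with characters
$z\mapsto z^c$ for $c\in\ZZ^n$. A subtorus is given by a sublattice, so it
makes sense over every field.
\item[$\Trop X$] the tropicalization in $\RR^n$ of a closed set
$X\subset\TT^n$, for the trivial valuation.
\item[$d_X(A)$] for irreducible $X$ and a subspace $A\subset\QQ^n$, the
transcendence degree of the functions $z^c$ on $X$, where
$c\in A\cap\ZZ^n$.
\item[$\nu_X(A)$] the difference $\dim A-d_X(A)$. It is nondecreasing
in~$A$.
\end{list}

We use the following standard facts \cite{BG,MS}. If $X/k$ is irreducible,
then $\Trop X$ consists of the vectors $(v(z_1),\dots,v(z_n))$, where $v$
runs over the real valuations of $k(X)$ that are trivial on~$k$. It is the
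support of a rational fan of pure dimension $\dim X$. Tropicalization
respects inclusions, finite unions and monomial maps, and it is unchanged
by translations and by field extensions. In particular, $d_X(A)$ is the
dimension of the projection of $\Trop X$ to the dual of $A\otimes\RR$.

\begin{lemma}\label{lem:family}
Fix a characteristic, and let $X_t\subset\TT^n$ be the zero set of
finitely many Laurent polynomials whose coefficients are integer
polynomials in a tuple~$t$. Then $\Trop X_t$ takes only finitely many
values, and each value is characterized by a quantifier-free formula
in~$t$ in the language of rings.
\end{lemma}

\begin{proof}
Embed the field containing $t$ in an algebraically closed valued field $L$
with value group $\RR$, so that it is trivially valued. Then $\Trop X_t$
is the set of valuation vectors of the points of $X_t(L)$. By quantifier
elimination for algebraically closed valued fields, the condition
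$w\in\Trop X_t$ is a fixed Boolean combination of equations $f(t)=0$ and
of linear inequalities in $w$ and the valuations of finitely many
polynomials $f(t)$. Each of these valuations is $0$ or~$\infty$.
\end{proof}

We next recall intersection theory on fans~\cite{AR}. All fans are
rational. A \emph{cycle} $Z$ of dimension $d$ is a balanced weighted fan of
pure dimension $d$, taken up to subdivision, and $|Z|$ is its support. We
allow real weights, and $Z$ is \emph{effective} if they are nonnegative.
Its cones of dimension $d$ and $d-1$ are called \emph{facets} and
\emph{ridges}. A \emph{PL function} is a continuous function that is
linear on the cones of some fan.

For a PL function $f$ there is a cycle $f\cdot Z$ of dimension $d-1$. Its
weight at a ridge depends only on the restriction of $f$ to $|Z|$ near an
interior point of that ridge, modulo linear functions. The operation is
bilinear, and the operations given by different functions commute. The
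degree of a $0$-cycle is its weight. If $d=1$, then $\deg(f\cdot Z)$ is
the weighted sum of the values of $f$ at the primitive vectors of the rays.

If $f$ is convex and $Z$ is effective, then $f\cdot Z$ is effective. If in
addition $Z$ is a subfan of a complete fan on which $f$ is strictly
convex, then every ridge in $|Z|$ receives positive weight. An integral
linear map $\lambda$ has a pushforward satisfying
$\lambda_*(\lambda^*g\cdot Z)=g\cdot\lambda_*Z$. For effective $Z$, the
cycle $\lambda_*Z$ is effective, and its support is the union of the images
of those facets in $|Z|$ on which $\lambda$ is injective.

A complete fan is \emph{projective} if it carries a strictly convex PL
function. Given finitely many rational cones, there is a unimodular
projective fan in which each of them is a union of cones. Indeed, one may
take the fan of a suitable hyperplane arrangement and resolve it by stellar
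subdivisions.

\begin{lemma}\label{lem:positive}
Let $Z$ be a cycle of dimension $d$ with positive weights that is a subfan
of a complete simplicial fan $\Delta$, and let $\omega$ be strictly convex
on~$\Delta$. Let $\lambda$ be an integral linear map, put
$e=\dim\lambda(|Z|)$, and for $s\le d$ put
$Z_s=\lambda_*(\omega^{d-s}\cdot Z)$.
\begin{enumerate}
\item[(a)] If $s>e$, then $Z_s=0$.
\item[(b)] The support of $Z_e$ contains every $e$-dimensional cone that
lies in $\lambda(|Z|)$.
\item[(c)] If $s\le e$, and $g$ is a convex PL function that is positive
away from the origin, then $\deg(g^s\cdot Z_s)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The cycle $\omega^{d-s}\cdot Z$ has positive weight on every
$s$-dimensional cone of~$Z$. Hence $Z_s$ is effective, and its support is
the union of the images of those $s$-dimensional cones on which $\lambda$
is injective. This gives~(a). By Carath\'eodory's theorem, the closed set
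$|Z_e|$ contains all of $\lambda(|Z|)$ outside finitely many cones of
smaller dimension, which gives~(b).

In (c) we have $Z_s\ne0$. By induction it is enough to show that
$g\cdot Y\ne0$ for every nonzero effective cycle $Y$ of dimension $t\ge1$.
Take $\omega'$ strictly convex on a complete fan adapted to~$Y$. Then
$\omega'^{\,t-1}\cdot Y$ is a nonzero effective $1$-cycle, so $g$ has
positive degree on it.
\end{proof}

The first of the two quoted theorems is \cite[Theorem~4.1]{dJ}.

\begin{theorem}[de Jong]\label{thm:dJ}
Let $X/k$ be an irreducible variety and let $g_1,\dots,g_n\in k(X)^*$.
There is a smooth irreducible projective variety $Y$, with $k(Y)$ a finite
extension of $k(X)$, on which the zeros and poles of the $g_i$ lie in a
strict normal crossings divisor.
\end{theorem}

The second is a standard fact of Kummer theory, valid in every
characteristic~\cite{BGH,BZ}.

\begin{theorem}\label{thm:kummer}
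Let $F$ be an algebraically closed field, and let $y$ be a finite tuple in
an extension field that is multiplicatively independent modulo~$F^*$.
There is an integer $l_0\ge1$ with the following property. If $l_0\mid l$,
and $X$ is the locus over $F$ of an $l$th root of~$y$, then the preimage of
$X$ under every power map $z\mapsto z^N$, $N\ge1$, is irreducible.
\end{theorem}

\section{Sums of Tropical Varieties over Different Fields}
\label{sec:sums}

\begin{definition}
A simplicial cycle with positive weights is \emph{Lorentzian} if it has the
following two properties.
\begin{enumerate}
\item[(L1)] Any two facets containing a point $w$ are joined by a chain of
facets containing $w$ in which consecutive members share a ridge.
\item[(L2)] For every cone $\tau$ of codimension two, the form
$\deg(\alpha\beta\cdot\Star\tau)$, on functions $\alpha,\beta$ that are
linear on the cones of $\Star\tau$, has at most one positive eigenvalue.
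\end{enumerate}
\end{definition}

This is Ross's local characterization of Lorentzian fans. The next two
results are essentially in \cite{BL,Ro}, and we give the short proofs in
the form that we need.

\begin{lemma}\label{lem:product}
If $Z_1$ and $Z_2$ are Lorentzian, then so is every simplicial subdivision
of $Z_1\times Z_2$.
\end{lemma}

\begin{proof}
Property (L1) passes to the product, by changing one factor at a time. It
passes to subdivisions because the old facets are convex.

For a two-dimensional cycle, the number of positive eigenvalues does not
depend on the fan structure. To see this, insert one new ray, and let
$\phi$ be the function that is positive on it and zero on the other rays.
Then $\phi$ is orthogonal to the old functions, whose divisors lie on the
old rays. It has negative square, since it is strictly concave across the
new ray.

Now let $\tau$ have codimension two in the subdivision, and let
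$\tau_1\times\tau_2$ be the smallest product cone containing it. As a
cycle,
\[
  \Star\tau\cong\Star\tau_1\times\Star\tau_2\times\RR^e
\]
for some $e\ge0$. Up to a positive multiple, this is either a
two-dimensional star in $Z_1$ or $Z_2$, or a product $C_1\times C_2$ of
$1$-cycles. In the first case (L2) holds by assumption. In the second, a
function on the product fan is a sum $\alpha_1+\alpha_2$, and its square is
$2\deg(\alpha_1\cdot C_1)\deg(\alpha_2\cdot C_2)$. This form has one
positive eigenvalue.
\end{proof}

\begin{proposition}\label{prop:hodge}
Let $Z$ be a Lorentzian cycle of dimension $d\ge2$ that is a subfan of a
unimodular projective fan $\Delta$. Let $f_3,\dots,f_d$ be convex functions
that are linear on the cones of~$\Delta$. Then the form
\[
  Q(\alpha,\beta)=\deg(\alpha\beta f_3\cdots f_d\cdot Z),
\]
on functions linear on the cones of $Z$, has at most one positive
eigenvalue.
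\end{proposition}

\begin{proof}
We use Alexandrov's argument, as presented by Shenfeld and van
Handel~\cite{SvH}. The case $d=2$ is (L2), so let $d\ge3$ and use
induction. By continuity we may take the $f_i$ strictly convex. After
adding a linear function, $f=f_3$ is positive away from the origin.

For a ray $\rho$ of $Z$, let $v_\rho$ be its primitive vector, and let
$\phi_\rho$ be the function that is $1$ at $v_\rho$ and $0$ on the other
rays. Put
\[
  Q_\rho(\alpha,\beta)=\deg(\phi_\rho\alpha\beta f_4\cdots f_d\cdot Z).
\]
This is the corresponding form on the Lorentzian cycle $\Star\rho$, and
$Q_\rho(f,f)>0$. The induction hypothesis therefore gives
\begin{equation}\label{eq:reverse}
  Q_\rho(\alpha,f)^2\ge Q_\rho(\alpha,\alpha)\,Q_\rho(f,f).
\end{equation}
Set $\mu_\rho=Q_\rho(f,f)/f(v_\rho)$, and define an inner product and an
operator by
\[
  \langle\alpha,\beta\rangle=\sum_\rho\mu_\rho\alpha(v_\rho)\beta(v_\rho),
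  \qquad
  (P\alpha)(v_\rho)=Q_\rho(\alpha,f)/\mu_\rho .
\]
Then $\langle P\alpha,\beta\rangle=Q(\alpha,\beta)$ and $Pf=f$. For
$\rho\ne\rho'$, the number $Q(\phi_\rho,\phi_{\rho'})$ is positive if
$\rho$ and $\rho'$ span a cone of $Z$, and is zero otherwise. By (L1) and
the Perron--Frobenius theorem, $1$ is the largest eigenvalue of $P$ and is
simple. On the other hand, \eqref{eq:reverse} gives
\[
  \langle P\alpha,P\alpha\rangle
  \ge\sum_\rho f(v_\rho)Q_\rho(\alpha,\alpha)
  =\langle P\alpha,\alpha\rangle ,
\]
so no eigenvalue lies strictly between $0$ and~$1$.
\end{proof}

A tropical variety need not be Lorentzian, but it is always the image of a
Lorentzian cycle. The construction below follows Luxton and Qu~\cite{LQ}.

\begin{lemma}\label{lem:model}
Let $X\subset\TT^n$ be irreducible of dimension $d$. There are a Lorentzian
cycle $Z$ of dimension $d$ and an integral linear map that sends $|Z|$ onto
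$\Trop X$.
\end{lemma}

\begin{proof}
For $d=0$ take the origin. Otherwise apply Theorem~\ref{thm:dJ} to the
coordinate functions of $X$. By blowing up the strata of the divisor in
order of increasing dimension, we may assume that every nonempty
intersection of its components is irreducible. Choose a very ample $L$ on
$Y$ such that $L+D$ is very ample for every component $D$. Add to the list
of components $2d+1$ general members of each of the systems $|L|$ and
$|L+D|$. Call the resulting divisors $D_1,\dots,D_t$, and write
$D_I=\bigcap_{i\in I}D_i$. By Bertini's theorems they cross normally, and
each $D_I$ of positive dimension is irreducible.

Let $\Lambda$ be the lattice of those $g\in k(Y)^*/k^*$ whose divisor has
the form $\sum v_i(g)D_i$, and regard the $v_i$ as vectors in the dual
lattice. If $\#J\le2d$ and $i\in J$, then $D_i$ is linearly equivalent to
an integer combination of the $D_l$ with $l\notin J$. So the $v_i$ with
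$i\in J$ are part of a basis. Hence the cones $\sigma_I$ spanned by
$\{v_i:i\in I\}$, for $D_I\ne\emptyset$, form a unimodular fan $Z$. It has
pure dimension $d$, because the added divisors are ample. Give a facet
$\sigma_I$ the weight $\#D_I$. The balancing condition at a ridge
$\sigma_I$ holds because principal divisors on the curve $D_I$ have degree
zero.

Suppose that $\dim D_I\ge2$. An added divisor $D_a$ with $a\notin I$ meets
every nonempty $D_{I\cup\{j\}}$, so the link of $\sigma_I$ is connected.
Connectedness of all links of positive dimension implies (L1), by induction
on the dimension.

If $\dim D_I=2$, then the form on $\Star\sigma_I$ is the intersection form
of the curves $D_j\cap D_I$ on the irreducible surface $D_I$. Indeed, the
off-diagonal entries agree by construction. The diagonal entries are
determined from them, on both sides, by the relations coming from those
$g\in\Lambda$ with $v_i(g)=0$ for all $i\in I$. So (L2) follows from the
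Hodge index theorem on~$D_I$.

A real valuation of $k(Y)$ that is trivial on $k$ has a center on $Y$. Its
restriction to $\Lambda$ lies in $\sigma_I$, where $I$ indexes the divisors
through the center. Conversely, every point of $\sigma_I$ comes from a
monomial valuation along a component of $D_I$. Since valuations of $k(X)$
extend to $k(Y)$, evaluation at the coordinate functions maps $|Z|$ onto
$\Trop X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sum}]
Put $S=\sum_j\Trop X_j$. If $\dim S=n$, then every projection of $S$ has
full dimension, which gives the stated inequalities.

For the converse, take a counterexample with $n$ minimal. The hypothesis
passes to images under surjective monomial maps. So for every hyperplane
$A\subset\QQ^n$, the projection of $S$ to the dual of $A$ has dimension
$n-1$. Thus $r=\dim S$ equals $n-1$. The hypothesis gives
\[
  d=\sum_j\dim X_j\ge r+1 .
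\]
In particular some $X_j$ is not a point, so $r\ge1$.

Fix fan structures on the $\Trop X_j$, and call
$\sigma_1+\dots+\sigma_m$ a \emph{sum cone} when each $\sigma_j$ is a facet
of $\Trop X_j$. A sum cone of dimension $r$ spans a hyperplane $c^\perp$
with $c\in\ZZ^n$, and we call $c$ a \emph{normal}. The normals span
$\QQ^n$. For if they lay in a hyperplane $A$, then every sum cone would
project to a set of dimension at most $n-2$ in the dual of~$A$.

We claim that for every normal $c$ and every index $i$, the map
\begin{equation}\label{eq:claim}
  \prod_j\Trop X_j\longrightarrow\RR^n\times\RR,\qquad
  (u_j)\longmapsto\Bigl(\sum_ju_j,\ c(u_i)\Bigr)
\end{equation}
has image of dimension at most $r$.

Grant the claim for a moment. Choose facets $\sigma_j$ whose sum has
dimension $r$, and let $E_j$ be the span of $\sigma_j$. The addition map
$\prod E_j\to\RR^n$ has rank $r$. By the claim, every element $(u_j)$ of
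its kernel satisfies $c(u_i)=0$ for all $i$ and all normals $c$. The
normals span, so the kernel is zero. Hence $d=r$, a contradiction.

We now prove the claim. Let $\kappa$ be a sum cone spanning $c^\perp$.
Choose a nonzero rational point $w\in\kappa$ such that every sum cone
containing $w$ spans $c^\perp$. Choose a unimodular projective fan
$\Delta'$ in $\RR^n$ in which $w$ spans a ray and every sum cone is a union
of cones. Let $h$ be strictly convex on $\Delta'$ and positive away from
the origin. Let $\alpha$ be the function on $\Delta'$ that is $1$ at $w$
and $0$ on the other rays. A sum cone that contains a point where
$\alpha>0$ also contains $w$, so $c$ vanishes on each of its summands.
Therefore, for $u_j\in\Trop X_j$,
\begin{equation}\label{eq:disjoint}
  \alpha(u_1+\dots+u_m)>0\quad\Longrightarrow\quad c(u_i)=0 .
\end{equation}

Let $Z$ be the product of the cycles attached to $X_1,\dots,X_m$ by
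Lemma~\ref{lem:model}. It has dimension $d$, and it comes with linear maps
$\pi_j$ that together send $|Z|$ onto $\prod\Trop X_j$. Put
\[
  \pi=\pi_1+\dots+\pi_m,\qquad \beta=|c\circ\pi_i|,
\]
and write $\alpha$ and $h$ also for their pullbacks by $\pi$. Choose a
unimodular projective fan $\Delta$ that contains a subdivision of $Z$ and
on whose cones $\alpha$, $\beta$ and $h$ are linear. Let $\omega$ be
strictly convex on $\Delta$. By Lemma~\ref{lem:product} and
Proposition~\ref{prop:hodge}, the form
\[
  Q(\phi,\psi)=\deg(\phi\psi\,h^{r-1}\omega^{d-r-1}\cdot Z)
\]
has at most one positive eigenvalue. We compute some of its values.

First, by Lemma~\ref{lem:positive}(a) and the projection formula, a product
of $r+1$ functions pulled back by $\pi$ has degree zero on
$\omega^{d-r-1}\cdot Z$. So
\[
  Q(\alpha,\alpha)=Q(\alpha,h)=Q(h,h)=0 .
\]

Second, \eqref{eq:disjoint} says that $\beta$ vanishes on the open subset
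$\{\alpha>0\}$ of $|Z|$. Hence $\alpha$ vanishes on the support of
$\beta\cdot Z$. So does $\beta$, which is locally linear wherever it is
nonzero. Thus
\[
  \alpha\beta\cdot Z=\beta^2\cdot Z=0 .
\]

Third, let $Z'=\pi_*(\omega^{d-r}\cdot Z)$. This effective $r$-cycle is
supported in the $r$-skeleton of $\Delta'$, so by balancing it is a
weighted subfan of $\Delta'$. Its support contains $\kappa$, by
Lemma~\ref{lem:positive}(b). Hence $h^{r-1}\cdot Z'$ has positive weight on
the ray through $w$, and
\begin{equation}\label{eq:nonzero}
  Q(\alpha,\omega)=\deg(\alpha h^{r-1}\cdot Z')>0 .
\end{equation}

Now put $g=h+\beta$, so that $Q(\alpha,g)=0$. Suppose that $Q(g,g)>0$. Then
$Q$ is negative semidefinite on $g^\perp$. The isotropic vector
$\alpha\in g^\perp$ is therefore orthogonal to $g^\perp$ as well as to $g$,
which contradicts \eqref{eq:nonzero}. So $Q(g,g)\le0$. Expanding, and using
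the vanishing statements above, we find
\[
  \deg(g^{r+1}\omega^{d-r-1}\cdot Z)=(r+1)\,Q(h,\beta)
  =\tfrac{r+1}{2}\,Q(g,g)\le0 .
\]
But $g$ is the pullback by $(\pi,c\circ\pi_i)$ of a convex function on
$\RR^n\times\RR$ that is positive away from the origin. By
Lemma~\ref{lem:positive}(c), the image of $|Z|$ under this map has
dimension at most $r$. This image is the image of \eqref{eq:claim}, so the
claim is proved.
\end{proof}

\begin{definition}
Let $X_j\subset\TT^n$ be irreducible over $k_j$, for $1\le j\le m$. The
tuple $(X_j)$ is \emph{rotund} if
\[
  \sum_j\nu_{X_j}(A)\le\dim A\qquad\text{for all subspaces $A\subset\QQ^n$.}
\]
It is \emph{free} if no nontrivial character is constant on any $X_j$. Both
properties depend only on the sets $\Trop X_j$.
\end{definition}

\begin{corollary}\label{cor:transverse}
If $(X_j)$ is rotund, then there are facets $\sigma_j$ of $\Trop X_j$ whose
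annihilators in $\QQ^n$ form a direct sum.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:sum} in $(\TT^n)^m$ to $m+1$ varieties, namely $X_j$
placed in the $j$th factor for each $j$, and the diagonal subtorus. To
check the hypothesis, let $A\subset(\QQ^n)^m$ have projections $A_j$, put
$B=\sum A_j$, and let $s:A\to B$ be addition. Then
\begin{align*}
  \dim A-\dim s(A)
  &\le\sum_j\dim A_j-\dim B\\
  &\le\sum_j\bigl(\dim A_j-\nu_{X_j}(B)\bigr)
  \le\sum_jd_{X_j}(A_j).
\end{align*}
This is the required inequality, since the diagonal contributes
$\dim s(A)$. So some product of facets $\prod\sigma_j$, together with the
diagonal, spans $(\RR^n)^m$. Taking annihilators gives the result.
\end{proof}

The following corollary is our replacement for the weak CIT. By
Lemma~\ref{lem:family}, it is uniform in families.

\begin{corollary}\label{cor:finite}
Let $X_j\subset\TT^n$ be nonempty closed sets over $k_j$ with
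$\sum_j\codim X_j>n$. There is a finite set
$C\subset\ZZ^n\smallsetminus\{0\}$, depending only on the sets
$\Trop X_j$, with the following property. If $H$ is a subtorus, $(Y_j)$ is
a rotund tuple in $H$, and each $X_j$ contains a translate of $Y_j$, then
some character in $C$ is trivial on~$H$.
\end{corollary}

\begin{proof}
Cover each $\Trop X_j$ by finitely many rational subspaces $E_j$ of
dimension at most $\dim X_j$. For each choice of $(E_1,\dots,E_m)$, the
dimensions of the annihilators add up to more than $n$. So there is a
nontrivial relation $c_1+\dots+c_m=0$ with $c_j\in E_j^\perp\cap\ZZ^n$. Fix
one such relation, and put its nonzero terms in~$C$.

Given $(Y_j)$, take facets $\sigma_j$ of $\Trop Y_j$ as in
Corollary~\ref{cor:transverse}. Each $\sigma_j$ is a convex subset of
$\Trop X_j$, so it lies in one of the subspaces $E_j$. The restrictions to
$H$ of the corresponding $c_j$ annihilate the $\sigma_j$ and add up to
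zero. Hence they all vanish.
\end{proof}

\section{Fusion of Fields in Arbitrary Characteristics}
\label{sec:fusion}

Fix $m\ge2$ and characteristics $p_1,\dots,p_m$. We consider structures
with $m$ field sorts $K_j$, predicates for subfields $k_j\subset K_j$, and
a predicate for a subgroup $\G\subset\prod K_j^*$. We put
\[
  \G_0=\G\cap\prod_jk_j^*,\qquad V=\G/\G_0 .
\]
Two cases are treated together. In the \emph{loose} case we require
$\G_0=\prod k_j^*$. In the \emph{exact} case the $p_j$ are equal, and we
require $\G_0=\{(a,\iota_2a,\dots,\iota_ma):a\in k_1^*\}$ for some field
isomorphisms $\iota_j:k_1\to k_j$. The amalgamation method is
Hrushovski's~\cite{Hr}. Our handling of the constants and of $\G$ is
modeled on Kirby~\cite{Ki} and Bays--Kirby~\cite{BK}.

The first axiom is the following.
\begin{enumerate}
\item[(A1)] The fields $k_j$ and $K_j$ are algebraically closed of
characteristic $p_j$, the group $\G$ is divisible, $\G_0$ has the
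prescribed form, and each projection induces an isomorphism
$V\to K_j^*/k_j^*$.
\end{enumerate}
Thus $V$ is a $\QQ$-vector space, and in the exact case $\G$ identifies the
groups $K_j^*$ themselves. For $z\in\G^n$ we write $z^{(j)}\in\TT^n(K_j)$
for its $j$th component and $\langle z\rangle$ for its span in $V$. For a
finite-dimensional subspace $U\subset V$, let $d_j(U)$ be the transcendence
degree over $k_j$ of the image of $U$ in $K_j^*/k_j^*$. Put
\[
  \nu_j(U)=\dim U-d_j(U),\qquad \delta(U)=\dim U-\sum_j\nu_j(U).
\]
The function $\delta$ is submodular. The remaining axioms are these.
\begin{enumerate}
\item[(A2)] $\delta(U)\ge0$ for every finite-dimensional $U\subset V$.
\item[(A3)] Let $(X_j)$ be a free rotund tuple in $\TT^n$, with $X_j$
defined over $K_j$, and let $E_j$ be a finite-dimensional $k_j$-vector
space of regular functions on $X_j$. Then there is $z\in\G^n$ such that,
for each $j$, the point $z^{(j)}$ lies on $X_j$ and is not a zero of any
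nonzero element of~$E_j$.
\end{enumerate}
For $m=2$, axiom (A2) is \eqref{eq:schanuel}. Axiom (A3) with
$X_j=\TT^1$ shows that $K_j\ne k_j$. So Theorem~\ref{thm:intro} is
contained in the following result.

\begin{theorem}\label{thm:fusion}
In both the loose and the exact case, the structures satisfying
\textup{(A1)--(A3)} are the models of a first-order theory. This theory is
consistent, complete and $\omega$-stable.
\end{theorem}

We need three lemmas. The geometry of Section~\ref{sec:sums} is used in the
first. For a tuple $F=(F_j)$ of fields $k_j\subset F_j\subset K_j$, define
$\delta_F$ in the same way as $\delta$, but with transcendence degrees
taken over the~$F_j$.

\begin{lemma}\label{lem:axiom}
Assume \textup{(A1)} and let $N\ge1$. The following are equivalent.
\begin{enumerate}
\item[(a)] $\delta_F(U)\ge0$ whenever $\dim U\le N$.
\item[(b)] Let $n\le N$, let $X_j\subset\TT^n$ be nonempty closed sets
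defined by equations over $F_j$ with $\sum\codim X_j>n$, and let $C$ be as
in Corollary~\ref{cor:finite}. If $z\in\G^n$ and $z^{(j)}\in X_j$ for all
$j$, then $z^c\in\G_0$ for some $c\in C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume (a), and let $z$ be as in (b). The lattice
$R=\{c\in\ZZ^n:z^c\in\G_0\}$ is saturated. It defines a subtorus $H$ whose
space of rational characters is $\langle z\rangle$. The locus of $z^{(j)}$
over the algebraic closure of $F_j$ is contained in $X_j$, and it is a
translate of a subvariety $Y_j$ of $H$. By (a), the tuple $(Y_j)$ is rotund
in $H$. So $C$ meets $R$.

Conversely, suppose that $\delta_F(U)<0$ with $\dim U=n\le N$. Lift a basis
of $U$ to $z\in\G^n$, and let $X_j$ be the locus of $z^{(j)}$ over $F_j$.
Then $\sum\codim X_j>n$, but $z^c\notin\G_0$ for all $c\ne0$. So (b) fails.
\end{proof}

Take $F_j=k_j$ and let the $X_j$ vary in families. By
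Lemma~\ref{lem:family}, condition (b) is a set of first-order sentences, so
(A2) is first-order. The same lemma shows that freeness and rotundity are
definable in families. So is irreducibility, as is well known, and hence
(A3) is first-order too. Let $T$ be the resulting theory.

Let $W\subset V$ be any subspace. We write $\G_W$ for its preimage in $\G$,
and $A_j(W)$ for the algebraic closure of the field generated by the $j$th
components of $\G_W$. This field contains $k_j$. If $U$ has finite
dimension modulo $W$, we define $\delta(U/W)$ by taking dimensions modulo
$W$ and transcendence degrees over the $A_j(W)$.

\begin{definition}
The subspace $W$ is \emph{strong} if $\delta(U/W)\ge0$ for all such $U$. An
\emph{isomorphism} $f:W\to W'$ between subspaces in two models is a tuple
of field isomorphisms $f_j:A_j(W)\to A_j(W')$ that carries the constants
onto the constants and $\G_W$ onto $\G_{W'}$. A tuple $x\in\G^r$ is
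\emph{independent} if $\delta(U)\ge r$ for all finite-dimensional
$U\supset\langle x\rangle$.
\end{definition}

We record the usual consequences of submodularity. Axiom (A2) says that $0$
is strong. If $W$ is strong and $\gamma\in\G$, then a subspace
$U\supset W+\langle\gamma\rangle$ that minimizes $\delta(U/W)$ is strong.
In particular, $U\supset W$ is strong if $\delta(U/W)=0$. For strong $W$ we
have $\delta(U)\ge\delta(U\cap W)$, and $W$ is the directed union of its
finite-dimensional strong subspaces. Finally, for strong $W$ we have
\begin{equation}\label{eq:closed}
  \G\cap\prod_jA_j(W)=\G_W,
\end{equation}
since any further element would have relative predimension $1-m<0$.

\begin{lemma}\label{lem:saturated}
The following hold in an $\aleph_1$-saturated model of $T$.
\begin{enumerate}
\item[(a)] If $\dim W<\infty$ and $(X_j)$ is a free rotund tuple in $\TT^n$
defined over the $A_j(W)$, then there is $z\in\G^n$ such that each
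$z^{(j)}$ is a generic point of $X_j$ over $A_j(W)$.
\item[(b)] If $W$ is strong and finite-dimensional, then there is
$\gamma\in\G$ such that $W+\langle\gamma\rangle$ is strong and
$\delta(\langle\gamma\rangle/W)=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Choose a countable field of definition $S_j\subset A_j(W)$ for $X_j$
such that $A_j(W)$ is algebraic over $k_jS_j$. The functions on $X_j$ given
by Laurent polynomials over $S_j$ span a $k_j$-vector space of countable
dimension. By (A3) and saturation, there is a point $z$ at which no nonzero
function in these spaces vanishes. This point is generic.

(b) We first show that independence is a partial type. Let $x\in\G^r$ and
$E=\langle x\rangle$. The inequality $\delta(E)\ge r$ forces $x^{(1)}$ to
be algebraically independent over $k_1$. Assume this algebraic
independence, and put $F=(k_1(x^{(1)}),k_2,\dots,k_m)$. Then
\begin{equation}\label{eq:indep}
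  \delta_F(U)=d_1(U+E)-r-\sum_{j\ge2}\nu_j(U)\ \ge\ \delta(U+E)-r,
\end{equation}
with equality if $U\supset E$. So $x$ is independent exactly when
$x^{(1)}$ is algebraically independent over $k_1$ and $\delta_F\ge0$. By
Lemmas~\ref{lem:family} and~\ref{lem:axiom}, this is a partial type in $x$.
Moreover, by \eqref{eq:indep}, a given finite part of it holds as soon as
$\delta(U)\ge r$ for all $U\supset E$ of dimension at most some
bound~$e\ge r$.

To satisfy this finite part, let each $X_j\subset\TT^{me}$ be a general
affine subspace of codimension $e$ defined over $k_j$. Its tropicalization
contains the cone on any $(m-1)e$ coordinate vectors, so
\[
  d_{X_j}(A)=\min\{\dim A,\ (m-1)e\}.
\]
The tuple $(X_j)$ is free and rotund. Take a generic point $z$ over the
constants, as in (a). Then $\delta(\langle z\rangle)=0$, so
$\langle z\rangle$ is strong. Let $x$ consist of the first $r$ coordinates
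of $z$. If $U\supset\langle x\rangle$ and $\dim U\le e$, then
\[
  \delta(U)\ge\delta(U\cap\langle z\rangle)
  =\dim(U\cap\langle z\rangle)\ge r .
\]
By saturation there are independent tuples of every length.

Let $\partial(U)$ be the minimum of $\delta$ on the finite-dimensional
subspaces containing $U$. This function is monotone and submodular, and
$\partial(W)=\delta(W)$. Take an independent tuple $x$ of length greater
than $\delta(W)$. Then $\partial(W+\langle x\rangle)>\partial(W)$, so by
submodularity some coordinate $\gamma$ of $x$ satisfies
$\partial(W+\langle\gamma\rangle)\ge\delta(W)+1$. Since
$\delta(\langle\gamma\rangle/W)\le1$, this $\gamma$ has the required
properties.
\end{proof}

For a strong subspace $W$ and a subspace $U\supset W$ of finite relative
dimension, let $N_j\subset U/W$ be the subspace of elements whose $j$th
component lies in $A_j(W)$. The sum $N=\sum N_j$ is direct, because
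$0\le\delta(N/W)\le\dim N-\sum\dim N_j$.

\begin{lemma}\label{lem:good}
In this situation there is $z\in\G^n$, lifting a basis of $U/W$, with the
following property. Let $X_j$ be the locus of $z^{(j)}$ over $A_j(W)$. Let
$f:W\to W'$ be an isomorphism, and let $z'$ be a tuple from the group $\G$
of the second model such that each $z'^{(j)}$ is a generic point of
$f_j(X_j)$ over $A_j(W')$. Then $f$ extends to an isomorphism
$U\to W'+\langle z'\rangle$ taking $z$ to $z'$.
\end{lemma}

We call such a tuple a \emph{good basis}.

\begin{proof}
Choose a basis that contains a basis $u_j$ of each $N_j$. The coordinates
of $z^{(j)}$ outside $u_j$ are multiplicatively independent modulo
$A_j(W)^*$. Replace $z$ by a suitable root in $\G$. By
Theorem~\ref{thm:kummer}, we may then assume for every $j$ that the locus
of these coordinates has irreducible preimage under all power maps.

Choose a compatible system of roots $z^{1/l}$ in $\G$. We choose a
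compatible system of roots of $z'$ in the second model so that the $j$th
component of $(u_j')^{1/l}$ is the image under $f_j$ of the $j$th component
of $u_j^{1/l}$. This prescribes at most one component of each coordinate.
The choice is possible in the exact case because $\G\to K_j^*$ is an
isomorphism, and in the loose case because $\G$ contains all roots of its
elements.

By irreducibility, the $j$th components of $z^{1/l}$ and $z'^{\,1/l}$ are
generic points of varieties that correspond under $f_j$. So $f_j$ extends
to a map taking the one to the other for all $l$, and then to the algebraic
closures. The groups $\G_U$ and $\G_{W'+\langle z'\rangle}$ are generated
by these roots together with $\G_W$ and $\G_{W'}$, so they correspond.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fusion}]
We have seen that the axioms are first-order. Three assertions remain.

\subsection*{Step I: $T$ is consistent}
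Call a structure \emph{partial} if it satisfies (A1) and (A2), except that
the maps $V\to K_j^*/k_j^*$ need only be injective. The structure with
$K_j=k_j$ and $\G=\G_0$ is partial. We enlarge it without changing the
constants.

Given a partial structure, consider a tuple $(X_j)$ in $\TT^n$ over the
$K_j$ of one of two kinds. Either it is free and rotund, or $n=1$, one
$X_j$ is a point whose class is not in the image of $V$, and the others are
$\TT^1$. The second kind is also rotund. Adjoin a generic point of each
$X_j$ to $K_j$ and take algebraic closures. Adjoin to $\G$ the resulting
tuple, together with a compatible system of its roots.

In either case the new space is $V\oplus\QQ^n$, and it injects into each
new group $K_j^*/k_j^*$. Let $U$ be a finite-dimensional subspace of it,
with image $A$ in $\QQ^n$. Then $d_j(U)\ge d_j(U\cap V)+d_{X_j}(A)$, so
\[
  \delta(U)\ge\delta(U\cap V)+\dim A-\sum_j\nu_{X_j}(A)\ge0 .
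\]
Thus the extension is partial. Take the union of a chain in which every
such task is eventually performed. Extensions of the second kind give
surjectivity in (A1). Those of the first kind give (A3), and their
witnesses persist because the constants do not change.

\subsection*{Step II: $T$ is complete}
Let $M$ and $M'$ be $\aleph_1$-saturated models. By \eqref{eq:closed}, an
isomorphism $f:W\to W'$ between finite-dimensional strong subspaces is an
isomorphism of substructures. We show that these maps have the
back-and-forth property. Every nonzero element of $K_j$ is a component of
some $\gamma\in\G$, so it suffices to extend $f$ to a given $\gamma$.
Choose $U\supset W+\langle\gamma\rangle$ minimizing $\delta(U/W)$. The
minimum is $0$ or~$1$.

If it is $1$, we may take $U=W+\langle\gamma\rangle$. All the loci are then
$\TT^1$, and Lemmas~\ref{lem:saturated}(b) and~\ref{lem:good} give the
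extension.

If it is $0$, we use induction on $\dim U/W$. Suppose first that some $N_j$
is nonzero, and let $u$ be a good basis for a line in $N_j$. Its components
other than $u^{(j)}$ are transcendental over the corresponding fields,
since $W$ is strong. By (A1) there is $u'$ in the group $\G$ of $M'$ with
$u'^{(j)}=f_j(u^{(j)})$. Its class is not in $W'$, so its other components
are likewise transcendental. By Lemma~\ref{lem:good}, $f$ extends to
$W+\langle u\rangle\to W'+\langle u'\rangle$. Both subspaces are strong,
having relative predimension $0$, and we continue by induction.

Suppose next that all the $N_j$ are zero. The loci of a good basis of $U/W$
then form a free tuple, which is rotund because $W$ is strong.
Lemmas~\ref{lem:saturated}(a) and~\ref{lem:good} extend $f$ to $U$. The
image has relative predimension $0$, so it is strong.

It follows that isomorphisms between finite-dimensional strong subspaces
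are elementary maps. By restriction, so are isomorphisms between arbitrary
strong subspaces. Any two models have $\aleph_1$-saturated elementary
extensions whose constant fields all have the same uncountable cardinality.
The zero subspaces of these extensions are isomorphic, so the models are
elementarily equivalent.

\subsection*{Step III: $T$ is $\omega$-stable}
Work in an $\aleph_1$-saturated and strongly $\aleph_1$-homogeneous model
$M$, and let $B$ be a countable subset. Choose a strong subspace $W$ of
countable dimension such that $B$ lies in the substructure
$A=(A_j(W),k_j,\G_W)$. Let $S$ be a countable elementary substructure of
$A$ that contains $B$ and a lift of every element of $W$. Then $A_j(W)$ is
algebraic over $S_jk_j$, the fields $S_j$ and $k_j$ are linearly disjoint
over $S_j\cap k_j$, and $\G_W$ is generated by $\G_0$ and $\G\cap\prod S_j$.

Hence every automorphism of the structure $(k_j,\G_0)$ that fixes the
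fields $S_j\cap k_j$ pointwise extends to an automorphism of $A$ over $S$.
This extension is elementary in $M$, by Step~II. So finite tuples of
constants realize only countably many types over $S$. The same then holds
for finite tuples from $A$, since each is algebraic over $S$ and finitely
many constants.

Every element of $M$ lies in some $A_j(U)$, where $U\supset W$ is strong
and of finite relative dimension. It is therefore algebraic over
$S\cup t\cup z$, where $z$ is a good basis of $U/W$ and $t$ is a finite
tuple from $A$. Enlarging $t$, we may assume that the loci of $z$ are the
members $X_{j,t}$ of one of countably many tuples of families.

Suppose that $(t,z)$ and $(t',z')$ arise in this way from the same
families, and that $t$ and $t'$ have the same type over $S$. Let $\tau$ be
an automorphism of $M$ over $S$ with $\tau(t)=t'$. It preserves $A$, and so
it preserves $W$ by \eqref{eq:closed}. Thus $\tau(z)$ and $z'$ have the
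same loci over $A$, and each spans a strong subspace together with $W$. By
Lemma~\ref{lem:good} and Step~II they have the same type over $A$.
Therefore $(t,z)$ and $(t',z')$ have the same type over~$S$.

So the pairs $(t,z)$ realize countably many types over $S$. Each element of
$M$ is algebraic over $S$ and such a pair, so there are only countably many
$1$-types over $S$, and hence over~$B$.
\end{proof}

\begin{remark}
In the exact case with $m=2$, the constants can be recovered from the two
additions. For $a\in k\smallsetminus\{0,1\}$ we have
\[
  k=\{x\in K: x+1=x\oplus1\ \text{ and }\ x+a=x\oplus a\},
\]
since for a nonconstant solution the elements $x$, $x+1$, $x+a$ would
violate~\eqref{eq:schanuel}. We do not know whether two fields of positive
characteristic can be fused over their multiplicative group without
defining a proper infinite subfield. Fusion of arbitrary strongly minimal
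structures over a common divisible group is also left open, since our
argument uses the Hodge index theorem.
\end{remark}

\end{document}
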